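\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\n}[1]{\left\|#1\right\|}

\begin{document}
\title[Generic solvability of the $2$D stationary Navier--Stokes equations]
{Generic solvability of the two-dimensional stationary Navier--Stokes equations with an arbitrary velocity at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
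We study the stationary Navier--Stokes equations on the whole plane and in plane exterior domains, with a prescribed velocity at infinity and with no smallness or symmetry assumption.
Around any non-zero uniform flow, we prove that the problem is solvable and locally well-posed for an open and dense set of forces. This holds in $L^q$ with $1<q\leq 6/5$, and in weighted spaces arbitrarily close to the threshold of integrability.
In particular, a steady flow past any obstacle exists at any Reynolds number once a suitable force bounded by $\varepsilon(1+|x|)^{-2}/\log(e+|x|)$ is added.
For any velocity at infinity, zero included, we also prove that a generic force in $L^q$ has infinitely many solutions with finite Dirichlet integral.
The problem for an individual force remains open.
\end{abstract}
\maketitle

\section{Introduction}
This paper is concerned with the stationary Navier--Stokes system
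\begin{align}\label{NS}
\begin{cases}
-\Delta v+(v\cdot\nabla)v+\nabla p=f,\qquad & x\in\Omega,\\
\div v=0, & x\in\Omega,\\
v=v_*, & x\in\partial\Omega,\\
v(x)\to v_\infty, & |x|\to\infty.
\end{cases}
\end{align}
The unknowns are the velocity $v$ and the pressure $p$. The force $f$, the boundary velocity $v_*$ and the vector $v_\infty\in\R^2$ are given.
Throughout, $\Omega=\R^2\setminus K$, where $K$ is either empty or a finite union of disjoint compact sets, each bounded by a smooth Jordan curve. The field $v_*$ is smooth and has zero flux through each of these curves.
A \emph{$D$-solution} is a field $v\in C(\Ob)$ with $\nabla v\in L^2(\Omega)$ which satisfies the differential equations in the sense of distributions, takes the boundary value $v_*$, and converges to $v_\infty$ uniformly.

The exterior problem goes back to Leray \cite{Le}, who solved the first three equations with a finite Dirichlet integral but could not verify the fourth.
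Whether \eqref{NS} is solvable for every $v_\infty$, even with $f=0$ and $v_*=0$, is one of the problems in the list of Yudovich \cite{Yu}.
Finn--Smith \cite{FS} gave an affirmative answer for small $v_\infty\neq0$.
After the works of Gilbarg--Weinberger \cite{GW} and Amick \cite{Am}, Korobkov--Pileckas--Russo \cite{KPR} proved that every unforced flow with finite Dirichlet integral has some uniform limit.
For Leray's solutions, this limit was identified with $v_\infty$ by Korobkov--Ren \cite{KR} at small Reynolds numbers, and recently by Zhang \cite{Zh} when the upper limit of the approximate Dirichlet integrals is less than $8\pi|v_\infty|^2$.
A conditional result for large symmetric data is due to Galdi; see \cite{Ga1}.

On the whole plane, Fujii--Tsurumi \cite{FT} established well-posedness around a non-zero uniform flow for small forces in critical anisotropic Besov spaces. Small forces in other spaces are treated in \cite[Section XII.5]{Ga} and by Watanabe \cite{Wa}.
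For compactly supported $f$, Guillod--Korobkov--Ren \cite{GKR} solved \eqref{NS} when $|v_\infty|$ is large compared with $f$, and when both $v_\infty$ and $\int f\,dx$ vanish. They single out the removal of these restrictions as the main open problem.
The case $v_\infty=0$ is delicate even for small forces. Decaying solutions were constructed under symmetry by Yamazaki \cite{Ya} and near radial flows by Maekawa--Tsurumi \cite{MT}, whereas Fujii proved ill-posedness in critical Besov spaces \cite{Fu1} and non-uniqueness of $L^2$ solutions for suitably constructed forces \cite{Fu2}.

The existence theorems above thus impose smallness or a special structure on the data.
Our purpose is to replace such assumptions by genericity of the force. For arbitrary $\Omega$ and $v_*$ as above, we prove the following.
\begin{itemize}
\item If $v_\infty\neq0$, then \eqref{NS} is solvable and locally well-posed for an open and dense set of forces. The perturbation which makes a smooth compactly supported force solvable can be kept below any prescribed non-integrable weight $w\leq(1+|x|)^{-2}$.
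\item For each $v_\infty\in\R^2$, including $v_\infty=0$, a generic force in $L^q$ has infinitely many $D$-solutions.
\item A generic force in $L^q$ has bounded solutions for all $v_\infty\in\R^2$ simultaneously, if the limit is understood in the mean over circles.
\end{itemize}
The second statement contrasts with the generic finiteness of stationary solutions in bounded domains \cite{FoT} and in three-dimensional exterior domains \cite{Ga2}.
We emphasize that we do not solve Leray's problem for a prescribed force such as $f=0$.

Let us describe the method.
We add to the equation a damping term of modulus at most $w$ which pulls $v$ towards $v_\infty$. A different auxiliary force was used by Guillod--Wittwer \cite{GuW} to prescribe a local mean of the velocity.
Since $\int w\,dx=\infty$, the energy estimate shows that $v$ is close to $v_\infty$ on a sequence of circles, which may be extremely sparse.
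The main step is to recover full decay from this information. The results of \cite{GW,KPR,GKR} do not apply here, because the damping term has unbounded support and is not known to be integrable.
We look at the most upstream point between two good circles at which $v$ deviates from $v_\infty$ by a fixed amount. Upstream of that point the flow has a definite direction. This lets us control the speed by a flux inequality for the Bernoulli function, and the angle by integration along rays.
For the multiplicity, we place a given flow in the field of a very large Lamb--Chaplygin dipole. This changes the velocity at infinity at the cost of a force which is arbitrarily small in $L^q$.

Section \ref{sec:ref} rewrites \eqref{NS} as an equation in a Banach space, and Section \ref{sec:main} contains the statements of the theorems. The estimates are collected in Section \ref{sec:key} and applied in Section \ref{sec:pf}.

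\section{Reformulation of the problem}\label{sec:ref}
We fix $1<q\leq6/5$ and $R_0\geq1$ with $K\subset B_{R_0}$, where $B_R$ is the open disk of radius $R$ about the origin. We write $s^*=2s/(2-s)$, $a^\perp=(-a_2,a_1)$ and $\nabla^\perp=(-\partial_2,\partial_1)$.

Let $v_\infty\neq0$, and choose the coordinates so that $v_\infty=\alpha e_1$ with $\alpha>0$.
For $u=v-\alpha e_1$ and $U=(u,p)$, the first equation of \eqref{NS} becomes
\[
\cN(U):=\cL U+(u\cdot\nabla)u=f,\qquad
\cL U:=-\Delta u+\alpha\partial_1u+\nabla p.
\]
Following Galdi \cite{Ga1,Ga}, we denote by $X=X(\Omega)$ the Banach space of pairs $U=(u,p)$ with $\div u=0$ and finite norm
\begin{align*}
\n{U}_X:={}&\n{u}_{L^{3q/(3-2q)}}+\n{\nabla u}_{L^{3q/(3-q)}}+\n{u_2}_{L^{q^*}}\\
&+\n{\partial_1u}_{L^q}+\n{\nabla^2u}_{L^q}+\n{p}_{L^{q^*}}+\n{\nabla p}_{L^q}.
\end{align*}
Let $X_0$ and $X_*$ consist of the pairs with $u|_{\partial\Omega}=0$ and $u|_{\partial\Omega}=v_*-v_\infty$, respectively. Both equal $X$ when $\Omega=\R^2$.
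We use the $L^q$ theory of the Oseen system \cite[Theorems VII.4.1 and VII.7.1]{Ga} in the form
\begin{align}\label{oseen}
\cL:X_0\to L^q(\Omega)\quad\text{is an isomorphism.}
\end{align}
Here the additive constant in $p$ is fixed by the Sobolev inequality.

Since $3q/(3-q)\leq2<q^*$, the Sobolev and Morrey inequalities show that, for $U\in X$, the field $u$ is continuous on $\Ob$, tends to zero at infinity, and satisfies
\begin{align}\label{emb}
\n{u}_{D}:=\n{u}_{L^\infty}+\n{\nabla u}_{L^2}\leq C\n{U}_X.
\end{align}
On every measurable subset of $\Omega$, the H\"older inequality gives
\begin{align}\label{bil}
\n{(u\cdot\nabla)z}_{L^q}\leq\n{u_1}_{L^\infty}\n{\partial_1z}_{L^q}+\n{u_2}_{L^{q^*}}\n{\partial_2z}_{L^2}.
\end{align}
Hence $\cN:X_*\to L^q(\Omega)$ is a continuous quadratic map, with derivative
\[
\cN'(U)Z=\cL Z+(u\cdot\nabla)z+(z\cdot\nabla)u,\qquad Z=(z,\pi)\in X_0.
\]

\begin{df}
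If $U=(u,p)\in X_*$ and $\cN(U)=f$, we call $v=v_\infty+u$ a \emph{strong solution} with force $f$ and limit $v_\infty$.
We call $U$, and also $v$, \emph{non-degenerate} if $\cN'(U):X_0\to L^q(\Omega)$ is an isomorphism.
\end{df}

By \eqref{emb}, a strong solution is a $D$-solution.
At a non-degenerate solution the problem is locally well-posed. Indeed, by the inverse function theorem, every nearby force in $L^q$ has exactly one nearby solution in $X_*$, which is non-degenerate and depends analytically on the force.

\section{Main results}\label{sec:main}
We consider weights $w$ such that
\begin{align}\label{weight}
w\in C^\infty(\R^2),\qquad 0\leq w(x)\leq(1+|x|)^{-2},\qquad\int_{\R^2}w\,dx=\infty.
\end{align}
Such a weight may be chosen below $\varepsilon(1+|x|)^{-2}/\log(e+|x|)$ for any $\varepsilon>0$. It may also vanish on a given disk and outside a given sector.

\begin{thm}\label{thm:1}
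Let $v_\infty\neq0$ and $f\in C_c^\infty(\Ob)$, and let $w$ satisfy \eqref{weight}.
Then there exists $h\in C^\infty(\Ob)$ with $|h|\leq w$ such that \eqref{NS}, with the force $f+h$, has a strong solution which is smooth on $\Ob$ together with its pressure.
\end{thm}

We call a Banach space $Y$ of forces \emph{admissible} if it has the following properties.
\begin{enumerate}
\item $Y$ is continuously embedded in $L^q(\Omega)$ and contains $C_c^\infty(\Ob)$ as a dense subspace.
\item For some $w$ satisfying \eqref{weight}, the set $\{h\in C^\infty(\Ob);\ |h|\leq w\}$ is a bounded subset of $Y$.
\end{enumerate}
The space $L^q(\Omega)$ is admissible. For every positive $w$ satisfying \eqref{weight}, so is
\[
Y_w:=\{f\in C(\Ob);\ f/w\to0\text{ as }|x|\to\infty\},\qquad\n{f}_{Y_w}:=\sup|f|/w.
\]
To verify (2) for $Y_w$, multiply $w$ by a function which tends to zero sufficiently slowly.

\begin{thm}\label{thm:2}
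Let $v_\infty\neq0$ and let $Y$ be admissible.
Then the forces for which \eqref{NS} has a non-degenerate strong solution form an open and dense subset of $Y$.
Moreover, for all $f$ in a residual subset of $Y$, the numbers $\alpha>0$ for which there is such a solution with limit $\alpha e_1$ form an open and dense subset of $(0,\infty)$.
\end{thm}

The next theorem also covers a fluid at rest at infinity.

\begin{thm}\label{thm:3}
Let $v_\infty\in\R^2$. For all $f$ in a residual subset of $L^q(\Omega)$, the problem \eqref{NS} has infinitely many $D$-solutions.
Furthermore, for such $f$, every strong solution with force $f$ and any non-zero limit is a locally uniform limit of $D$-solutions with force $f$ and limit $v_\infty$.
If $v_\infty\neq0$, these $D$-solutions can be taken to be non-degenerate strong solutions.
\end{thm}

For a weaker notion of solution, one force serves all velocities at infinity.

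\begin{thm}\label{thm:4}
There is a residual subset of $L^q(\Omega)$ with the following property.
For every $f$ in this set and every $v_\infty\in\R^2$, the first three equations of \eqref{NS} have a bounded distributional solution $v\in C(\Ob)$ such that
\[
\lim_{r\to\infty}\int_0^{2\pi}|v(r\cos\theta,r\sin\theta)-v_\infty|^2\,d\theta=0.
\]
\end{thm}

\begin{rem}
We add some comments on the scope of these theorems.
\begin{enumerate}
\item If $w>0$, Theorem \ref{thm:2} with $Y=Y_w$ shows that $h$ in Theorem \ref{thm:1} can be taken with compact support. We do not know whether Theorem \ref{thm:1} holds for integrable weights. In particular, we claim nothing in the scaling critical spaces of \cite{FT}.
\item Let $v_\infty\neq0$. For generic $f\in L^q$, and hence for some arbitrarily small $f$, the set $\cN^{-1}(f)$ is unbounded in $X_*$. Indeed, by Theorems \ref{thm:2} and \ref{thm:3} it accumulates locally at a flow with a different limit. Thus $\cN$ is not proper, and no a priori bound in $X$ in terms of $\n{f}_{L^q}$ exists. This is compatible with uniqueness among small solutions.
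\item The solutions in Theorem \ref{thm:4} are not claimed to have finite Dirichlet integral.
\end{enumerate}
\end{rem}

\section{Key estimates}\label{sec:key}
Except in Lemma \ref{lem:dipole}, we let $v_\infty=\alpha e_1$ with $\alpha>0$.
The field $v_*-v_\infty$ has zero flux through each boundary curve. Hopf's construction (see \cite[Section IX.4]{Ga}) therefore provides a divergence-free $A\in C_c^\infty(\Ob)$ with $A|_{\partial\Omega}=v_*-v_\infty$ such that
\begin{align}\label{hopf}
\left|\int_\Omega(z\cdot\nabla)A\cdot z\,dx\right|\leq\frac14\n{\nabla z}_{L^2}^2
\end{align}
for all divergence-free $z\in H^1_{\rm loc}(\Ob)$ vanishing on $\partial\Omega$. We put $A=0$ if $\Omega=\R^2$.

We also need a cut-off operator. Fix $\chi\in C_c^\infty(B_{3R_0})$ with $\chi=1$ on $B_{2R_0}$.
If $u$ is divergence-free outside $B_{R_0}$ and has zero flux through $\partial B_{R_0}$, we write $u=\nabla^\perp\psi$ there, with $\psi$ of mean zero on $B_{3R_0}\setminus B_{R_0}$, and set
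\[
\mathcal C(u,p):=\bigl(\nabla^\perp((1-\chi)\psi),\ (1-\chi)p\bigr).
\]
This pair vanishes on $B_{2R_0}$ and equals $(u,p)$ outside $B_{3R_0}$. The operator $\mathcal C$ maps the zero-flux pairs of $X(\Omega)$, as well as $X(\R^2)$, boundedly into both $X(\R^2)$ and $X_0(\Omega)$.

We begin with the damped problem. Let $\sigma(u):=u/\sqrt{1+|u|^2}$.

\begin{lemm}\label{lem:damp}
Let $f\in C_c^\infty(\Ob)$ and let $w$ satisfy \eqref{weight}. There exists $U=(u,p)\in C^\infty(\Ob)$ with $\nabla u\in L^2(\Omega)$ such that
\[
\cN(U)+w\sigma(u)=f,\qquad\div u=0,\qquad u|_{\partial\Omega}=v_*-v_\infty,
\]
and
\begin{align}\label{circles}
\max_{|x|=r_k}|u(x)|\to0\qquad\text{for some increasing sequence }r_k\to\infty.
\end{align}
\end{lemm}

\begin{proof}
We first seek $u=A+z$ on $\Omega\cap B_n$, with $n$ large and with a divergence-free $z\in H^1_0(\Omega\cap B_n)$, extended by zero. Put $g=f-\cN(A,0)\in C_c^\infty(\Ob)$. Testing with $z$ and using \eqref{hopf} and $|\sigma|\leq1$, we obtain
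\[
\frac34\n{\nabla z}_{L^2}^2+\int_\Omega w\,\sigma(u)\cdot u\,dx\leq\int_\Omega g\cdot z\,dx+C.
\]
By \eqref{weight}, we can fix $\rho$ so that $B_\rho$ contains the support of $g$ and
\[
m:=\int_{\Omega\cap B_\rho}w\,dx\geq2\n{g}_{L^1}+1.
\]
Let $\bar z$ be the mean of $z$ over $B_\rho$. The Poincar\'e inequality and $|u|\leq\sigma(u)\cdot u+1$ yield
\begin{align*}
\int_\Omega g\cdot z\,dx&\leq\n{g}_{L^1}|\bar z|+C\n{\nabla z}_{L^2},\\
m|\bar z|&\leq\int_\Omega w\,\sigma(u)\cdot u\,dx+C\bigl(1+\n{\nabla z}_{L^2}\bigr).
\end{align*}
Combining these inequalities, we find
\begin{align}\label{apriori}
\n{\nabla z}_{L^2}^2+|\bar z|+\int_\Omega w\,\sigma(u)\cdot u\,dx\leq C
\end{align}
with $C$ independent of $n$. The Galerkin method thus gives a weak solution on each $\Omega\cap B_n$, and a subsequence converges weakly in $H^1_{\rm loc}(\Ob)$ to a weak solution on $\Omega$. The limit satisfies \eqref{apriori} by lower semicontinuity and Fatou's lemma. It is smooth on $\Ob$, together with its pressure, by the local regularity theory for the Stokes system.

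It remains to prove \eqref{circles}. For large $j$, let $Q_j=\{2^j<|x|<2^{j+1}\}$, let $m_j$ be the mean of $u$ over $Q_j$, and put $d_j=\n{\nabla u}_{L^2(Q_j)}$. The Poincar\'e inequality gives
\[
\int_{Q_j}w|u-m_j|^2dx\leq4^{-j}\int_{Q_j}|u-m_j|^2dx\leq Cd_j^2.
\]
Suppose that $|m_j|\geq2\eta>0$ for all large $j$. At each point of $Q_j$, either $|u|\geq\eta$ or $|u-m_j|\geq\eta$, so that
\[
\int_{Q_j}w\,dx\leq C_\eta\Bigl(d_j^2+\int_{Q_j}w\,\sigma(u)\cdot u\,dx\Bigr).
\]
The right-hand side is summable, contrary to \eqref{weight}. Hence $m_j\to0$ along a subsequence.
By Fubini's theorem, $Q_j$ contains a circle about the origin on which
$\int_0^{2\pi}(|u-m_j|^2+|\partial_\theta u|^2)\,d\theta\leq Cd_j^2$, and hence $|u-m_j|\leq Cd_j$. This proves \eqref{circles}.
\end{proof}

The next lemma is the core of the existence proof. The separate treatment of the pressure, the speed and the angle goes back to \cite{GW}, and the use of the Hardy space for the pressure follows \cite{KPR}. A related flux inequality, for the vorticity, appears in \cite[Lemma 2.3]{Zh}.

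\begin{lemm}\label{lem:unif}
Let $v=\alpha e_1+u$ and $p$ be smooth on $\R^2$ and satisfy
\[
-\Delta v+(v\cdot\nabla)v+\nabla p=g,\qquad\div v=0,\qquad|g(x)|\leq C(1+|x|)^{-2}.
\]
Assume that $\nabla v\in L^2(\R^2)$ and that \eqref{circles} holds. Then $u(x)\to0$ as $|x|\to\infty$.
\end{lemm}

\begin{proof}
\emph{Step 1: the pressure.} We claim that, after a constant is subtracted from $p$,
\begin{align}\label{press}
\nabla p\in L^2,\qquad
\lim_{|x|\to\infty}\left(|p(x)|+\int_{\R^2}\frac{|\nabla p(y)|+|g(y)|}{|x-y|}\,dy\right)=0.
\end{align}
We have $\Delta p=2\det\nabla v+\div g$. By \cite{CLMS}, $\det\nabla v$ belongs to the Hardy space $\mathcal H^1(\R^2)$. Consequently, $\Delta p_1=2\det\nabla v$ has a continuous solution vanishing at infinity with $\nabla p_1\in L^2$ and $\nabla^2p_1\in L^1$; see \cite[Chapter 3]{He}. The function
\[
p_2(x)=\frac1{2\pi}\int_{\R^2}\frac{(x-y)\cdot g(y)}{|x-y|^2}\,dy
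\]
solves $\Delta p_2=\div g$, vanishes at infinity, and has $\nabla p_2\in L^s$ for all $1<s<\infty$.

Thus $p-p_1-p_2$ is harmonic. We compute its gradient at a point by averaging against a radial mollifier of radius $R$, and insert $\nabla p=\Delta v-(v\cdot\nabla)v+g$. Since $\nabla v\in L^2$ implies $\n{v}_{L^2(B_R)}=O(R\log R)$, the average is $O(R^{-1}\log R)$. So this harmonic function is constant, and we may assume $p=p_1+p_2$.

For $F\in C_c^\infty(\R^2)$, the potential $\int|F(y)||x-y|^{-1}dy$ vanishes at infinity. It is bounded by $\n{\nabla F}_{L^1}$, by integration by parts in the radial variable, and also by $C\n{F}_{L^{3/2}\cap L^3}$. The space $C_c^\infty$ is dense in $\{F\in L^2;\ \nabla F\in L^1\}$ and in $L^{3/2}\cap L^3$. Applying the first bound to $\nabla p_1$, and the second to $\nabla p_2$ and $g$, we obtain \eqref{press}.

\smallskip
\emph{Step 2: a flux inequality.} Set
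\[
\omega=\partial_1v_2-\partial_2v_1,\qquad\Phi=p+\tfrac12(|v|^2-\alpha^2).
\]
Since $\Delta v=\nabla^\perp\omega$, we have $v\cdot\nabla\Phi=v\cdot\nabla^\perp\omega+v\cdot g$. Hence, for every compactly supported Lipschitz function $\varphi$,
\[
\int\varphi\,v\cdot\nabla\Phi\,dx=\int\bigl(\varphi\,v\cdot g-\varphi\omega^2-\omega\,v\cdot\nabla^\perp\varphi\bigr)dx.
\]
Let $Q$ be a closed disk or annulus, and let $\tau\geq\max_{\partial Q}|\Phi|$. The function
\[
\Psi=\mathbf 1_Q\,(|\Phi|-\tau)_+\operatorname{sgn}\Phi
\]
is Lipschitz and satisfies $\Psi\nabla\Phi=\frac12\nabla\Psi^2$. We take $\varphi=\min\{1,(s-x_1)_+\}\Psi$ and write $S_s=\{s-1<x_1<s\}$. This gives
\begin{align}\label{flux}
\begin{aligned}
\frac12\int_{S_s}v_1\Psi^2dx\leq{}&\int_{\{x_1<s\}}\bigl(|v||g||\Psi|+\omega^2|\Psi|+|v||\omega||\nabla\Psi|\bigr)dx\\
&+\int_{S_s}|v||\omega||\Psi|\,dx.
\end{aligned}
\end{align}
For the term with $g$, we note that for all $s\in\R$ and $r\geq0$,
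\begin{align}\label{gsum}
\sum_{j\geq0}\n{g}_{L^2(S_{s-j}\setminus B_r)}\leq C\sum_{j\geq0}(1+r+|s-j|)^{-\frac32}\leq C(1+r)^{-\frac12}.
\end{align}

\smallskip
\emph{Step 3: the most upstream bad point.} Suppose that the conclusion fails. Then there is $\eta\in(0,\alpha/2)$ such that, for infinitely many $k$, the annulus $D_k=\{r_k\leq|x|\leq r_{k+1}\}$ contains a point where $|u|\geq\eta$. We consider only such $k$, and take them so large that $r_k>2$ and $|u|<\eta$ on $\partial D_k$.
Among these points of $D_k$, choose one, $x^k$, with the smallest first coordinate $s_k$. It lies in the interior of $D_k$. On
\[
H_k:=D_k\cap\{x_1<s_k\}
\]
we have $|u|<\eta$, and therefore
\begin{align}\label{forward}
\alpha/2\leq v_1\leq|v|\leq3\alpha/2\qquad\text{on }H_k.
\end{align}
We shall reach a contradiction by proving that $u(x^k)\to0$.

We first check that
\begin{align}\label{gradsmall}
\sup\{|\nabla v(y)|;\ \operatorname{dist}(y,H_k)<1/2\}\to0.
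\end{align}
Starting from $x\in H_k$, move in the direction $-e_1$ until $\partial D_k$ is reached, and then follow that boundary circle. On this path $|u|<\eta$, and the path meets every circle $\partial B_t(x)$ with $1/2<t<1$. On one of these circles, $v$ differs from its mean over $B_1(x)$ by at most $C\n{\nabla v}_{L^2(B_1(x))}$. Hence $\n{v}_{H^1(B_1(x))}$ is bounded independently of $x$ and $k$.
Since $g$ is bounded, the interior estimates for the Stokes system \cite[Section IV.4]{Ga} give a uniform bound in $W^{2,4}(B_{1/2}(x))$. So $\nabla v$ is equicontinuous on these disks. Its $L^2$ norm on them tends to zero uniformly, and \eqref{gradsmall} follows.

\smallskip
\emph{Step 4: the speed.} We apply \eqref{flux} with $Q=D_k$ and $\tau=\tau_k:=\max_{\partial D_k}|\Phi|$. By \eqref{circles} and \eqref{press}, $\tau_k\to0$. Put
\[
M_k=\sup_{s\leq s_k}\n{\Psi}_{L^2(S_s)}<\infty.
\]
For $s\leq s_k$, all the integrands in \eqref{flux} vanish almost everywhere outside $H_k$. On $H_k$, the functions $v$ and $\Psi$ are bounded uniformly in $k$, and $|\nabla\Psi|\leq|\nabla p|+C|\nabla v|$. Thus \eqref{press}, \eqref{gsum} and \eqref{forward} imply
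\[
M_k^2\leq C\bigl(r_k^{-1/2}+\n{\nabla v}_{L^2(D_k)}\bigr)M_k+C\n{\nabla v}_{L^2(D_k)}.
\]
Hence $M_k\to0$.

By \eqref{press} and \eqref{gradsmall}, the oscillation of $\Phi$ on $B_{1/4}(x^k)$ tends to zero. If this disk meets $\partial D_k$, it contains a point where $|\Phi|\leq\tau_k$. Otherwise its left half lies in $D_k\cap S_{s_k}$, and contains a point where $|\Phi|\leq\tau_k+CM_k$. In both cases $\Phi(x^k)\to0$, that is, $|v(x^k)|\to\alpha$.

\smallskip
\emph{Step 5: the angle.} Let $\vartheta=\arctan(v_2/v_1)$ on the open set $\{v_1>0\}$, which contains $\overline{H_k}$. The equations give
\[
|v|^2\nabla\vartheta=v_1\nabla v_2-v_2\nabla v_1=-\bigl((v\cdot\nabla)v\bigr)^\perp=\nabla\omega+\nabla^\perp p-g^\perp.
\]
By \eqref{forward}, the function $\Theta=\vartheta-\omega/|v|^2$ therefore satisfies
\[
|\nabla\Theta|\leq C\bigl(|\nabla p|+|g|+|\nabla v|^2\bigr)\qquad\text{on }H_k.
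\]
Every ray from $x^k$ whose direction has negative first component stays in $H_k$ until it first meets $\partial D_k$. At that point $\Theta=o(1)$, uniformly in the direction, by \eqref{circles} and \eqref{gradsmall}. Integrating along these rays and averaging over their directions, we obtain
\[
|\Theta(x^k)|\leq o(1)+C\int_{H_k}\frac{|\nabla p|+|g|+|\nabla v|^2}{|y-x^k|}\,dy.
\]
The contribution of $|\nabla p|+|g|$ tends to zero by \eqref{press}. That of $|\nabla v|^2$ is at most $C\sup_{H_k}|\nabla v|^2+C\n{\nabla v}_{L^2(D_k)}^2$, which also tends to zero. Since $\omega(x^k)\to0$ by \eqref{gradsmall}, we get $\vartheta(x^k)\to0$.
Together with Step 4, this yields $u(x^k)\to0$, which contradicts $|u(x^k)|\geq\eta$.
\end{proof}

We next pass from uniform convergence to integrability. We shall use the following consequence of the Fourier transform:
\begin{align}\label{liou}
\begin{gathered}
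\text{if }d\in L^{s_1}(\R^2)+L^{s_2}(\R^2)\text{ with }1<s_1,s_2<\infty,\quad\div d=0,\\
\text{and }(-\Delta\pm\alpha\partial_1)\operatorname{curl}d=0,\quad\text{then }d=0.
\end{gathered}
\end{align}
Indeed, $(-\Delta\pm\alpha\partial_1)\Delta d=0$, so $\widehat d$ is supported at the origin and $d$ is a polynomial.
The last part of the next proof adapts an argument of Galdi--Sohr \cite{GS}.

\begin{lemm}\label{lem:X}
Under the assumptions of Lemma \ref{lem:unif}, $(u,p)\in X(\R^2)$ for a suitable choice of the additive constant in $p$.
\end{lemm}

\begin{proof}
We keep the notation of the previous proof. Now $v$ is bounded, so the interior estimates show that $\nabla v\to0$ at infinity. Moreover, $\Phi\to0$ at infinity and $\nabla\Phi\in L^2$.

For $\tau>0$, we apply \eqref{flux} on a disk $Q$ outside which $|\Phi|\leq\tau$. Since $v_1\geq\alpha/2$ outside a fixed disk and $\Phi$ is bounded, the finite number $M=\sup_{s\in\R}\n{\Psi}_{L^2(S_s)}$ satisfies $M^2\leq C(1+M)$, with $C$ independent of $\tau$.
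Letting $\tau\to0$, we get $\sup_s\n{\Phi}_{L^2(S_s)}<\infty$. As $\partial_1\Phi\in L^2$, it follows that $\Phi\in L^\infty_{x_1}L^2_{x_2}$. The inequality $\n{\phi}_{L^\infty(\R)}^2\leq\n{\phi}_{L^2}\n{\phi'}_{L^2}$ then gives
\[
\n{\Phi}_{L^6}^6\leq\n{\Phi}_{L^\infty_{x_1}L^2_{x_2}}^4\n{\partial_2\Phi}_{L^2}^2<\infty.
\]

Consider the symmetric trace-free tensor
\[
T=v\otimes v-\tfrac12|v|^2I-\tfrac12\alpha^2\operatorname{diag}(1,-1)-\nabla v-(\nabla v)^{\mathsf T}.
\]
It vanishes at infinity and satisfies $\div T=g-\nabla\Phi$, that is,
\[
(\partial_1-i\partial_2)(T_{11}+iT_{12})=g_1+ig_2-(\partial_1+i\partial_2)\Phi.
\]
Since $g\in L^{3/2}$ and $\Phi\in L^6$, this equation has a solution in $L^6$, by the Hardy--Littlewood--Sobolev and Calder\'on--Zygmund inequalities. Liouville's theorem identifies that solution with $T_{11}+iT_{12}$.
As $\nabla v\in L^2\cap L^\infty$, we infer that
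\[
(v_1+iv_2)^2-\alpha^2=(u_1+iu_2)(2\alpha+u_1+iu_2)\in L^6.
\]
Because $u\to0$ at infinity, this means that $u\in L^6$. Consequently
\[
F:=\cL(u,p)=g-(u\cdot\nabla)u\in L^{3/2}.
\]

Let $\mathcal T$ be the Fourier multiplier with symbol
\[
\frac{i\xi_1}{|\xi|^2+i\alpha\xi_1}\Bigl(I-\frac{\xi\otimes\xi}{|\xi|^2}\Bigr).
\]
It is bounded on $L^s$ for $1<s<\infty$ by Lizorkin's theorem; see \cite[Section VII.4]{Ga}. By \eqref{liou}, $\partial_1u=\mathcal TF$. Since $\nabla u_2=-(\partial_1u)^\perp\in L^{3/2}$ and $u_2\in L^6$, we also have
\[
u_2(x)=\mathcal SF(x):=-\frac1{2\pi}\int_{\R^2}\frac{(x-y)\cdot(\mathcal TF)^\perp(y)}{|x-y|^2}\,dy.
\]
The operator $\mathcal S$ is bounded from $L^s$ to $L^{s^*}$ for $1<s<2$. For every $R>0$, we therefore have
\[
F+\mathcal K_RF=g-\mathbf 1_{B_R}(u\cdot\nabla)u,
\]
where
\[
\mathcal K_RG:=\mathbf 1_{\R^2\setminus B_R}\bigl(u_1\mathcal TG+(\mathcal SG)\,\partial_2u\bigr).
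\]
The norm of $\mathcal K_R$ on $L^s$ is at most $C_s\bigl(\n{u}_{L^\infty(\R^2\setminus B_R)}+\n{\nabla u}_{L^2(\R^2\setminus B_R)}\bigr)$. For large $R$, it is less than $1/2$ for both $s=q$ and $s=3/2$.
The function $g-\mathbf 1_{B_R}(u\cdot\nabla)u$ lies in $L^q\cap L^{3/2}$. Hence the Neumann series, which represents $F$ in $L^{3/2}$, converges in $L^q$ as well. Thus $F\in L^q$.
By \eqref{oseen} and \eqref{liou}, $(u,p)$ coincides with $\cL^{-1}F\in X(\R^2)$ up to a constant in the pressure.
\end{proof}

The next two lemmas provide non-degenerate solutions.

\begin{lemm}\label{lem:dense}
Pairs with bounded support are dense in $X_0$ and in $X_*$. If a pair is smooth on $\Ob$, its approximations can be chosen smooth on $\Ob$.
\end{lemm}

\begin{proof}
Let first $\Omega=\R^2$. Suppose that $d\in L^{q'}$ annihilates $\cL(\nabla^\perp\psi,\pi)$ for all $\psi,\pi\in C_c^\infty(\R^2)$. Then $\div d=0$ and $(-\Delta-\alpha\partial_1)\operatorname{curl}d=0$, so $d=0$ by \eqref{liou}. By the Hahn--Banach theorem and \eqref{oseen}, smooth compactly supported pairs are dense in $X(\R^2)$.

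For general $\Omega$ and $U$ in $X_0$ or $X_*$, choose smooth compactly supported $W_n\to\mathcal CU$ in $X(\R^2)$. Then $U-\mathcal C\mathcal CU+\mathcal CW_n$ has bounded support, agrees with $U$ near $\partial\Omega$, and converges to $U$. It is smooth if $U$ is.
\end{proof}

\begin{lemm}\label{lem:nondeg}
For every $U\in X_*$, there exists $Z\in X_0$ with bounded support such that $U+tZ$ is non-degenerate for all sufficiently small $t\neq0$. If $U$ is smooth on $\Ob$, then so is $Z$.
\end{lemm}

\begin{proof}
For each $U\in X$, the operator $\cN'(U)-\cL:X_0\to L^q$ is compact. Indeed, by \eqref{bil}, its part outside $B_R$ tends to zero in operator norm as $R\to\infty$. Its part inside $B_R$ is compact by \eqref{bil} and the compact embedding of $W^{2,q}(\Omega\cap B_R)$ into $H^1\cap L^\infty$. Hence $\cN'(U)$ is a Fredholm operator of index zero.

We show that $(A,0)\in X_*$ is non-degenerate. Since $3q/(3-2q)\leq q'$, the estimate \eqref{emb} gives $\n{z}_{L^{q'}}\leq C\n{(z,\pi)}_X$. The identity
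\[
\int_\Omega\cL(z,\pi)\cdot z\,dx=\n{\nabla z}_{L^2}^2
\]
holds for $(z,\pi)\in X_0$ with bounded support, and thus on all of $X_0$ by Lemma \ref{lem:dense}. If $\cN'(A,0)(z,\pi)=0$, this identity and \eqref{hopf} give $\n{\nabla z}_{L^2}^2\leq\frac14\n{\nabla z}_{L^2}^2$. So $z=0$ and $\pi=0$. Being injective and of index zero, $\cN'(A,0)$ is an isomorphism.

By Lemma \ref{lem:dense}, we can choose $Z\in X_0$ with bounded support, smooth if $U$ is, so close to $(A,0)-U$ that $U+Z$ is non-degenerate.
The operators $\cL^{-1}\cN'(U+tZ)-I$ are compact and depend affinely on $t$, and $\cL^{-1}\cN'(U+tZ)$ is invertible at $t=1$. By the analytic Fredholm theorem \cite{St}, applied to the complexification, it is invertible for all $t$ outside a set without accumulation points in $\mathbb C$.
\end{proof}

Finally, we show how to change the velocity at infinity. We write
\[
[z]^2:=\sup_{r\geq R_0}\int_0^{2\pi}|z(r\cos\theta,r\sin\theta)|^2d\theta.
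\]

\begin{lemm}\label{lem:dipole}
There is an absolute constant $C_0$ with the following property. Let $a,b\in\R^2$ satisfy
\begin{align}\label{step}
0<|a-b|<|b|,
\end{align}
and let $v$ be a strong solution with force $f$ and limit $a$. For every $\varepsilon>0$, there is a non-degenerate strong solution $v'$ with limit $b$ and with a force $f'$ such that $\n{f'-f}_{L^q}<\varepsilon$ and
\begin{align}
\n{v'-v}_{L^\infty(\Omega\cap B_{1/\varepsilon})}&<\varepsilon,\label{d1}\\
\n{v'}_{L^\infty}&<\max\{\n{v}_{L^\infty},C_0|b|\}+\varepsilon,\label{d2}\\
\n{v'-v}_D&<C_0|b|,\label{d3}\\
[v'-v]&<C_0|b|^{\frac34}|a-b|^{\frac14}.\label{d4}
\end{align}
\end{lemm}

\begin{proof}
In view of \eqref{emb}, \eqref{bil} and Lemma \ref{lem:dense}, applied in the coordinates adapted to $a$, we may assume that $v=a$ and $p=0$ outside a disk $B_\rho$ with $\rho>3R_0$. In view of Lemma \ref{lem:nondeg}, we may also disregard the non-degeneracy of $v'$. Both reductions cause arbitrarily small errors in the quantities to be estimated. We now choose the coordinates so that $b=\beta e_1$ with $\beta>0$.

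We recall the Lamb--Chaplygin dipole; see \cite{MH}. Let $\mu$ be the first positive zero of the Bessel function $J_1$, and put
\[
\psi=\begin{cases}
\dfrac{2J_1(\mu r)}{\mu J_1'(\mu)}\sin\theta,& r\leq1,\\[2mm]
(r-r^{-1})\sin\theta,& r\geq1.
\end{cases}
\]
This function is $C^2$, is smooth up to the unit circle from both sides, and satisfies $\Delta\psi=-\mu^2\psi\mathbf 1_{B_1}$. Hence
\[
E=-\nabla^\perp\psi,\qquad P=\tfrac12(1-|E|^2)-\tfrac12\mu^2\psi^2\mathbf 1_{B_1}
\]
solve the Euler equations $(E\cdot\nabla)E+\nabla P=0$ and $\div E=0$. The field $\Delta E$ is bounded and supported in $\overline{B_1}$. For $|x|>1$ we have
\[
E_1-iE_2=1-(x_1+ix_2)^{-2}.
\]
In particular, $(E-e_1,P)\in X(\R^2)$. Moreover, by \eqref{step}, there is a point $y$ with
\[
\beta E(y)=a,\qquad|y|^{-2}=\delta:=|a-b|/\beta<1.
\]

For $R\geq1$, set $E_R(x)=\beta E(y+x/R)$ and $P_R(x)=\beta^2P(y+x/R)$. These again solve the Euler equations. As $R\to\infty$, we have $E_R\to a$ and $\nabla P_R\to0$ with all derivatives on bounded sets.
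Write $E_R-a=\nabla^\perp\psi_R$ with $\psi_R(0)=0$, and define
\[
v_R=v+E_R-a-\nabla^\perp(\chi\psi_R),\qquad p_R=p+P_R.
\]
Then $v_R=v$ near $\partial\Omega$, and $(v_R,p_R)=(E_R,P_R)$ outside $B_\rho$. So $v_R$ is a strong solution with limit $b$ and some force $f_R$.

On bounded sets, $v_R-v\to0$ and $\nabla(p_R-p)\to0$ with all derivatives. Thus $f_R\to f$ in $L^q(\Omega\cap B_\rho)$. Outside $B_\rho$ we have $f=0$ and $f_R=-\Delta E_R$, and
\[
\n{\Delta E_R}_{L^q}=\beta R^{\frac2q-2}\n{\Delta E}_{L^q}\to0,
\]
because $q>1$. Hence $f_R\to f$ in $L^q(\Omega)$.

For large $R$, the field $v'=v_R$ clearly satisfies \eqref{d1} and \eqref{d2}. It satisfies \eqref{d3} because $|a|<2\beta$, $\n{E_R}_{L^\infty}=\beta\n{E}_{L^\infty}$ and $\n{\nabla E_R}_{L^2(\R^2)}=\beta\n{\nabla E}_{L^2(\R^2)}$.
For \eqref{d4}, we use $|E(x)-e_1|\leq C\min\{1,|x|^{-2}\}$. The mean of $|E-e_1|^2$ over the circle $\partial B_t(y)$ is at most $C\delta^2$ if $t\leq|y|/2$, and at most $C/t\leq C\delta^{1/2}$ otherwise. Therefore $[E_R-a]\leq C\beta\delta^{1/4}$, which gives \eqref{d4}.
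\end{proof}

\section{Proofs of main results}\label{sec:pf}
With these lemmas at hand, we prove the four theorems in turn.

\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $U=(u,p)$ be given by Lemma \ref{lem:damp}, and put $h=-w\sigma(u)$. Then $h$ is smooth, $|h|\leq w$, and $\cN(U)=f+h$.
The pair $\mathcal CU$ is smooth on $\R^2$, and its force equals $h$ outside a disk. So it satisfies the assumptions of Lemma \ref{lem:unif}. By Lemma \ref{lem:X} and the smoothness of $U$ on $\Ob$, we have $U\in X_*$ after subtracting a constant from $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Openness follows from the inverse function theorem and the embedding $Y\subset L^q$.

For density, it suffices to approximate $f\in C_c^\infty(\Ob)$. Let $w$ be the weight in the definition of admissibility, and let $0<\varepsilon<1$. Theorem \ref{thm:1}, applied with $\varepsilon w$, gives a smooth $U\in X_*$ with $\n{\cN(U)-f}_Y\leq C\varepsilon$. With $Z=(z,\pi)$ from Lemma \ref{lem:nondeg}, we have
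\[
\cN(U+tZ)=\cN(U)+t\,\cN'(U)Z+t^2(z\cdot\nabla)z.
\]
The coefficients of $t$ and $t^2$ belong to $C_c^\infty(\Ob)\subset Y$. Hence, for small $t\neq0$, the pair $U+tZ$ is non-degenerate and $\n{\cN(U+tZ)-f}_Y\leq(C+1)\varepsilon$.

For the last assertion, we intersect the open dense sets corresponding to the limits $\alpha e_1$ with rational $\alpha>0$. For $f$ in this residual set, the good values of $\alpha$ are dense.
To see that they form an open set, fix divergence-free fields $A^0,A^1\in C_c^\infty(\Ob)$ with traces $v_*$ and $e_1$, and write $u=A^0-\alpha A^1+z$. The space $X_0$ does not depend on $\alpha$, and the equation is polynomial in $(\alpha,z,\pi)\in(0,\infty)\times X_0$. So the implicit function theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
We equip $C(\Ob)$ with the topology of locally uniform convergence, which is metrizable and has a countable base $\mathcal V$.
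For an open set $V\subset C(\Ob)$, let $\mathcal F(V)$ be the set of forces in $L^q$ having a strong solution in $V$ with some non-zero limit. For $b\neq0$, let $\cG(V,b)$ be the set of forces having a non-degenerate strong solution in $V$ with limit $b$. This set is open. Let $\cG(V,0)$ be the set of forces having a $D$-solution in $V$ with limit $0$. We claim that
\begin{align}\label{meagre}
\mathcal F(V)\setminus\cG(V,b)\quad\text{is meagre for every }b\in\R^2.
\end{align}

The theorem follows from this claim. Indeed, outside the union of the sets \eqref{meagre} with $b=v_\infty$ and $V\in\mathcal V$, the asserted approximation property holds. Fix $a\notin\{0,v_\infty\}$. By Theorem \ref{thm:2}, after a further nowhere dense set is removed, there is a strong solution with limit $a$. It is a locally uniform limit of solutions with limit $v_\infty$, none of which equals it. So there are infinitely many of these.

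Let first $b\neq0$. Any $a\notin\{0,b\}$ can be joined to $b$ by a finite sequence whose consecutive terms satisfy \eqref{step}, as one sees by subdividing a path in $\R^2\setminus\{0\}$. Repeated use of Lemma \ref{lem:dipole}, or of Lemma \ref{lem:nondeg} if $a=b$, shows that $\mathcal F(V)\subset\overline{\cG(V,b)}$. Thus the set in \eqref{meagre} lies in the boundary of an open set, and is nowhere dense.

For $b=0$, it now suffices to prove that $\cG(V,e_1)\setminus\cG(V,0)$ is meagre.
Let $\Sigma$ be the countable set of finite sequences $\gamma=(a_0,\dots,a_n)$ in $\mathbb Q^2$ such that $a_0=e_1$ and each pair $(a,b)=(a_{j-1},a_j)$ satisfies \eqref{step}. For $n\geq1$, write $\gamma^-=(a_0,\dots,a_{n-1})$.
Let $\mathcal B(V)$ be the set of forces $f$ for which there is a family $\{v_\gamma\}_{\gamma\in\Sigma}$ of strong solutions with force $f$ having the following properties.
\begin{itemize}
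\item The closure of the family is contained in $V$.
\item For $\gamma=(a_0,\dots,a_n)$, the limit of $v_\gamma$ is $a_n$.
\item If $n\geq1$, the pair $(v,v')=(v_{\gamma^-},v_\gamma)$ satisfies \eqref{d1}--\eqref{d4} with $(a,b)=(a_{n-1},a_n)$, with $\varepsilon=2^{-n}$, and with $2C_0$ in place of $C_0$.
\end{itemize}
We show that
\begin{align}\label{tree}
\cG(V,e_1)\setminus\mathcal B(V)\quad\text{is meagre.}
\end{align}

We may assume that the open set $\cG(V,e_1)$ is non-empty. In the Banach--Mazur game, two players alternately choose non-empty open subsets
$\mathcal O_0\supset\mathcal O_0'\supset\mathcal O_1\supset\mathcal O_1'\supset\cdots$
of $\cG(V,e_1)$. By \cite[Theorem 8.33]{Ke}, \eqref{tree} holds if the second player has a strategy ensuring $\bigcap_m\mathcal O_m'\subset\mathcal B(V)$.
Enumerate $\Sigma$ as $\gamma_0=(e_1),\gamma_1,\gamma_2,\dots$, in such a way that $\gamma^-$ always precedes $\gamma$.

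Given $\mathcal O_0$, the second player picks a force in it and a corresponding non-degenerate solution in $V$ with limit $e_1$. Let $V'$ be an open neighborhood of this solution with $\overline{V'}\subset V$. The inverse function theorem gives a ball $\mathcal O_0'\subset\mathcal O_0$ and a branch of solutions $\mathcal O_0'\ni f\mapsto v_{\gamma_0}(f)\in V'$, which is continuous in $\n{\cdot}_D$ by \eqref{emb}.

Given $\mathcal O_m$ with $m\geq1$, put $\gamma=\gamma_m=(a_0,\dots,a_n)$. The continuous branch $v_{\gamma^-}$ is already defined on $\mathcal O_m$. Pick $f\in\mathcal O_m$ and apply Lemma \ref{lem:dipole} to $v_{\gamma^-}(f)$ with $b=a_n$.
If $\varepsilon$ in that lemma is small enough, then $f'\in\mathcal O_m$, $v'\in V'$, and the pair $(v_{\gamma^-}(f'),v')$ satisfies the four required inequalities. These inequalities are strict, and both of their sides are continuous in $\n{\cdot}_D$. Hence the inverse function theorem at $v'$ gives a ball $\mathcal O_m'\subset\mathcal O_m$ and a continuous branch $v_\gamma$ on it, with values in $V'$, for which they persist.
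Every $f\in\bigcap_m\mathcal O_m'$ belongs to $\mathcal B(V)$, and \eqref{tree} is proved.

Finally, let $f\in\mathcal B(V)$. The vectors $a_n=(2/3)^ne_1$ satisfy $|a_{n-1}-a_n|=|a_n|/2$, so we may put $v^{(n)}=v_{(a_0,\dots,a_n)}$. By \eqref{d3},
\[
\n{v^{(n)}-v^{(n-1)}}_D\leq2C_0(2/3)^n.
\]
Hence $v^{(n)}$ converges to some $v\in V$ uniformly on $\Ob$, and the gradients converge in $L^2$. The limit satisfies the boundary condition and the weak form of the equations with force $f$; a pressure is provided by de Rham's theorem. Since $v^{(n)}$ tends to $a_n$ at infinity and $a_n\to0$, the uniform convergence gives $v(x)\to0$ as $|x|\to\infty$.
Therefore $\mathcal B(V)\subset\cG(V,0)$, and \eqref{meagre} holds for $b=0$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:4}]
Take $V=C(\Ob)$ in the preceding proof. By Theorem \ref{thm:2} and \eqref{tree}, the set $\mathcal B(V)$ is residual in $L^q$. Let $f\in\mathcal B(V)$. The case $v_\infty=0$ has just been treated.

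If $v_\infty\neq0$, choose rational vectors $a_0=e_1,a_1,a_2,\dots$ whose consecutive terms satisfy \eqref{step} and such that $|a_n-v_\infty|\leq C2^{-n}$. Put $v^{(n)}=v_{(a_0,\dots,a_n)}$.
By \eqref{d1} and \eqref{d2}, this sequence is uniformly bounded and converges locally uniformly on $\Ob$. Its limit $v$ is thus a bounded distributional solution of the first three equations of \eqref{NS}. By \eqref{d4},
\[
[v-v^{(n)}]\leq C\sum_{j>n}2^{-j/4}.
\]
Since $v^{(n)}$ tends to $a_n$ uniformly at infinity, it follows that
\[
\limsup_{r\to\infty}\Bigl(\int_0^{2\pi}|v(r\cos\theta,r\sin\theta)-v_\infty|^2d\theta\Bigr)^{\frac12}\leq C2^{-n/4}
\]
for every $n$. Letting $n\to\infty$ finishes the proof.
\end{proof}

\end{document}
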